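\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bh}{\hat{\beta}}
\newcommand{\bi}{\beta_\infty}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mst}{mst}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Subsets of Rectifiable Curves in Metric Spaces:\\ The Analyst's TSP with Matching Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the traveling salesman theorem of Jones, Okikiolu and Schul from Hilbert space to all metric spaces, and in particular to all Banach spaces. The length of a shortest path through a set is comparable to the diameter of the set plus a square sum of local flatness numbers. The flatness of a ball is the triangle inequality excess of the best sample of the set in that ball. We also prove the conjecture of David and Schul that their necessary condition holds without doubling, in a sharp endpoint form. Finally, for every continuum in Hilbert space we show that the classical Jones sum is comparable to length minus diameter. This answers a question of Krandel.

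\noindent{\bf Mathematics Subject Classification:} 28A75
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Basic Notation and Definitions}
Throughout, $K$ is a nonempty bounded metric space and $|xy|$ is the distance between $x$ and $y$. The new results are stated in subsection \ref{s:new}.

\subsubsection*{Balls and Nets. Multiresolution Families}
Balls $B(x,r)$ are closed, and $r(Q)$ is the radius of the ball $Q$. A set is \emph{$\epsilon$-separated} if distinct points of it are more than $\epsilon$ apart. A set $Y$ is \emph{$\epsilon$-dense for $E$} if every point of $E$ is at distance at most $\epsilon$ from some point of $Y$. An \emph{$\epsilon$-net} of $E$ is a subset of $E$ with both properties. Given $A>1$ and $2^{-n}$-nets $X_n$ of $K$, not necessarily nested, we call
\[
\G=\{B(x,A2^{-n}):x\in X_n,\ n\in\Z\}
\]
a \emph{multiresolution family} for $K$. It is indexed by the pairs $(x,n)$. A number is \emph{dyadic} if it is an integer power of $2$.

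\subsubsection*{Length}
For a finite set $F$, let $\ell(F)$ be the minimum of $\sum|x_ix_{i+1}|$ over all orderings of $F$, and let $\mst(F)$ be the length of a minimal spanning tree of $F$. Thus $\ell(F)\le2\mst(F)$. Set
\[
\ell(K)=\sup\{\ell(F):F\subset K\text{ finite}\}.
\]
This is the least $L$ for which $K$ is a $1$-Lipschitz image of a subset of $[0,L]$ (see Lemma \ref{l:param}). So if $K$ lies in a Banach space, or in any complete geodesic space, $\ell(K)$ is the length of a shortest curve containing $K$.

We write $\cH^1_\rho(E)$ for the infimum of $\sum\diam U_i$ over countable covers of $E$ by sets of diameter at most $\rho$, and $\cH^1=\lim_{\rho\to0}\cH^1_\rho$. A \emph{continuum} is a compact connected metric space.

\subsubsection*{The $\beta$ Numbers}
If $K$ lies in a Banach space, its Jones number in a ball $Q$ is
\[
\beta_K(Q)=\frac1{r(Q)}\ \inf_{\mathsf L\text{ line}}\ \sup_{z\in K\cap Q}\dist(z,\mathsf L).
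\]
In a metric space one uses the triangle inequality in place of lines. Put
\[
\partial_1(x,y,z)=|xy|+|yz|-|xz|,
\]
and let $\partial(x,y,z)$ be the minimum of $\partial_1$ over the orderings of the three points. The minimum is attained when $|xz|$ is a longest side. Put $D(E)=\sup_{x,y,z\in E}\partial(x,y,z)$. Then $D(E)\le\diam E$. Moving one point by $\epsilon$ changes $\partial$ by at most $2\epsilon$, so
\begin{equation}\label{e:stable}
D(E)\le D(Y)+6\epsilon\qquad\text{if $Y$ is $\epsilon$-dense for $E$.}
\end{equation}
The metric $\beta$ number of \cite{DS} is given by $\bi(Q)^2=D(K\cap Q)/r(Q)$.

We introduce a smaller quantity. For $Q=B(x,A2^{-n})\in\G$ set
\begin{equation}\label{e:def}
\bh(Q)^2=\frac1{r(Q)}\inf\{D(Y):Y\subset K\text{ is $2^{-n}$-dense for }K\cap Q\}.
\end{equation}
So $\bh(Q)$ is small when $K\cap Q$ can be sampled, at the resolution of the net, by points that are almost collinear. By \eqref{e:stable}, $\bh^2\le\bi^2\le\bh^2+6/A$.

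\subsection{The Analyst's Traveling Salesman Problem}
\subsubsection*{Overview}
The problem is to estimate $\ell(K)$ from the flatness of $K$ at all locations and scales. Jones \cite{J} solved it in the plane and Okikiolu \cite{O} in $\R^d$. Schul \cite{S} removed the dependence on the dimension: if $K$ lies in a Hilbert space and $A$ is large, then
\begin{equation}\label{e:schul}
\diam K+\sum_{Q\in\G}\beta_K(Q)^2r(Q)\sim_A\ell(K).
\end{equation}
Gaps in the proof of the upper bound on the sum were repaired in \cite{BM1,BM2} and in \cite{K}. Characterizations are also known in some other special settings, such as Carnot groups \cite{Li} and Ahlfors $1$-regular metric spaces \cite{H2,S-AR}.

\subsubsection*{More Details}
Three directions of later work on \eqref{e:schul} concern us.

In $\ell_p$, $1<p<\infty$, Badger and McCurdy \cite{BM1,BM2} proved a sufficient condition with exponent $\min(p,2)$ on $\beta_K$ and a necessary condition with exponent $\max(p,2)$. Both exponents are sharp, so no power of $\beta_K$ gives a characterization when $p\ne2$. They note in \cite{BM2} that a characterization in infinite-dimensional non-Hilbert Banach spaces is unknown.

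In a general metric space, Hahlomaa \cite{H} proved that $\ell(K)\lesssim\diam K+\sum\bi(Q)^2r(Q)$. The converse is false, already in the plane with the $\ell_1$ norm \cite[Example 3.3.1]{S-survey}. David and Schul \cite{DS} proved that $\sum\bi(Q)^pr(Q)\lesssim\cH^1(\Gamma)$ when $p>2$ and $\Gamma$ is connected and \emph{doubling}, with a constant depending on the doubling constant. They conjectured that doubling is not needed \cite[Remark 1.6]{DS}.

For a Jordan arc, the Jones sum is comparable to the length minus the distance between the endpoints. This is due to Bishop \cite{B} in $\R^d$ and to Krandel \cite{K} in Hilbert space. Krandel asked whether the upper bound holds, with $\cH^1$ as the length, for curves that are not injective. He also asked for a version in $\ell_p$.

\subsection{New Results}\label{s:new}
With $\bh$ in place of $\beta_K$, both halves of \eqref{e:schul} hold in every metric space.

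\begin{theorem}\label{t:nec}
For every bounded metric space $K$, every $A>1$ and every multiresolution family,
\[
\sum_{Q\in\G}\bh(Q)^2r(Q)\lesssim_A\ell(K)-\diam K.
\]
\end{theorem}

\begin{theorem}\label{t:suf}
There are absolute constants $A_0$ and $C$ such that for every bounded metric space $K$, every $A\ge A_0$ and every multiresolution family,
\[
\ell(K)\le C\Big(\diam K+\sum_{Q\in\G}\bh(Q)^2r(Q)\Big).
\]
\end{theorem}

\begin{cor}
Let $A\ge A_0$. A bounded subset $K$ of any Banach space lies in a rectifiable curve if and only if $\sum_\G\bh(Q)^2r(Q)<\infty$. The length of a shortest such curve is comparable to $\diam K+\sum_\G\bh(Q)^2r(Q)$, with constants depending only on $A$.
\end{cor}

Next we determine exactly how much summability the larger numbers $\bi$ have.

\begin{theorem}\label{t:weak}
For every bounded metric space $K$, every $A>1$ and every $\lambda>0$,
\[
\sum_{Q\in\G,\ \bi(Q)>\lambda}r(Q)\lesssim_A\lambda^{-2}\big(\ell(K)-\diam K\big).
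\]
Consequently, if $\phi:[0,2]\to[0,\infty)$ is nondecreasing and $\int_0^2\phi(t)t^{-3}dt<\infty$, then
\[
\sum_{Q\in\G}\phi(\bi(Q))\,r(Q)\lesssim_{A,\phi}\ell(K)-\diam K.
\]
If the integral diverges and $A\ge2$, the last sum is unbounded over continua with $\cH^1\le2$.
\end{theorem}

For a continuum $\Gamma$ we have (Appendix \ref{a:param})
\begin{equation}\label{e:cont}
\ell(\Gamma)-\diam\Gamma\le2\big(\cH^1(\Gamma)-\diam\Gamma\big).
\end{equation}
So the case $\phi(t)=t^p$, $p>2$, proves the conjecture of David and Schul.

Finally we return to the Jones numbers.

\begin{theorem}\label{t:hilb}
Let $\Gamma$ be a continuum in a Hilbert space, and let $\G$ be a multiresolution family for $\Gamma$ with $A\ge20$. Then
\[
\sum_{Q\in\G}\beta_\Gamma(Q)^2r(Q)\sim_A\cH^1(\Gamma)-\diam\Gamma.
\]
The upper bound on the sum holds for all $A>1$. It also holds, with exponent $p\ge2$ in place of $2$ and a constant depending on $A,p,c$, in any Banach space whose unit vectors satisfy $1-\frac12\|u+v\|\ge c\|u-v\|^p$ with $c>0$.
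\end{theorem}

The distance between the endpoints of a curve is at most its diameter. So this gives the upper bounds that Krandel asked for, both in Hilbert space and in $\ell_p$.

\begin{rem}\label{r:partial}
All the upper bounds on sums use only that $X_n$ is $2^{-n}$-separated. In particular, Theorem \ref{t:hilb} strengthens \cite[Theorem 1.1]{S}. Our proofs do not use any earlier traveling salesman theorem.
\end{rem}

\begin{rem}
Theorem \ref{t:suf} cannot hold with coefficient $1$ in front of $\diam K$. For Bishop's example $\{0,1,i\epsilon\}\subset\mathbb C$ with $0<\epsilon<1/(2A)$, every $\bh(Q)$ vanishes, while $\ell(K)>\diam K$.
\end{rem}

\subsubsection*{Outline}
Section \ref{s:nec} proves the upper bounds in Theorems \ref{t:nec} and \ref{t:weak}. As in \cite{O,S,DS}, a ball can fail to be flat because an arc in it bends, or because it contains two arcs. For the first case we telescope lengths of inscribed polygons, which is Okikiolu's idea. We choose the polygons by charging a fee for each vertex, as in the truncated variation of \L ochowski \cite{Lo}. For the second case we telescope the contents $\cH^1_\rho$. This replaces the cores and martingales of \cite{S}, and it also handles the lack of doubling.

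Section \ref{s:suf} proves Theorem \ref{t:suf}. Like \cite{J,H}, it refines a graph scale by scale. The new difficulty is that the good samples in two neighboring balls are unrelated, so switching from one to the other has a cost that $\bh$ does not measure. We use Section \ref{s:nec} to bound the total switching cost over all scales by a multiple of the length. We then refine $J$ scales at a time, so that on average only a fraction $1/J$ of this cost is paid.

Section \ref{s:hilb} proves Theorem \ref{t:hilb}. The example for Theorem \ref{t:weak} is in the appendix.

\subsubsection*{Constants}
The letter $C$ denotes an absolute constant, which may change from line to line. Subscripts on $\lesssim$ and $\sim$ show any other dependence. Our value of $A_0$ is very large, and we have not tried to reduce it.

\section{Proof of Theorems \ref{t:nec} and \ref{t:weak}}\label{s:nec}

\subsection{Preliminaries, Notation and Definitions}
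We may assume that $L=\ell(K)<\infty$. In this section the sets $X_n\subset K$ need only be $2^{-n}$-separated. The following lemma is proved in the appendix.

\begin{lemma}\label{l:param}
There are a compact set $Z$ with $\{0,L\}\subset Z\subset[0,L]$ and a $1$-Lipschitz map $\gamma$ of $Z$ onto the completion $\overline K$. Moreover,
\[
e:=L-|\gamma(0)\gamma(L)|\le2\big(\ell(K)-\diam K\big).
\]
\end{lemma}

We fill the gaps of $Z$ with new segments, and add a segment of large length $R$ at each end. Precisely, define a pseudometric on $I_0=[-R,L+R]$ by
\[
d(u,v)=\min\Big\{|u-v|,\ \min_{a,b\in Z}\big(|u-a|+|\gamma(a)\gamma(b)|+|b-v|\big)\Big\}.
\]
The triangle inequality holds because $\gamma$ is $1$-Lipschitz. The quotient metric space $\Sigma$ contains $\overline K$ isometrically. The quotient map is a $1$-Lipschitz extension of $\gamma$, and we call it $\gamma$ as well. By definition,
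\begin{equation}\label{e:glue}
|\gamma(u)y|=\min_{a\in Z}\big(|u-a|+|\gamma(a)y|\big)\qquad(u\in I_0,\ y\in\overline K).
\end{equation}
Put $\Lambda=L+2R$. The two endpoints of $\gamma$ are at distance $\Lambda-e$ from each other and at distance at least $R$ from $K$. {\bf In this section, balls are balls of $\Sigma$.} No constant will depend on $R$.

We will use the following telescoping bound repeatedly. If $\Phi:(0,\infty)\to[\Lambda-e,\Lambda]$ is nonincreasing and $0<a<b$, then
\begin{equation}\label{e:tele}
\sum_{n\in\Z}\big(\Phi(a2^{-n})-\Phi(b2^{-n})\big)\le\lceil\log_2(b/a)\rceil\,e.
\end{equation}

\subsection{Non-Flat Arcs}
For a finite set $P\subset I_0$, let $V(P)$ be the length of the polygon inscribed in $\gamma$ at the points of $P$ and the endpoints of $I_0$. Then $\Lambda-e\le V(P)\le\Lambda$, and adding points does not decrease $V$.

\begin{lemma}\label{l:straight}
There are finite sets $P_t\subset I_0$, $t$ dyadic, such that $\sum_tt\,\#P_t\le2e$ and
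\[
\partial_1(\gamma(u),\gamma(v),\gamma(w))\le3t\qquad\text{if $u\le v\le w$ and $[u,w]\cap P_t=\emptyset$.}
\]
\end{lemma}
\begin{proof}
Let $P_t$ maximize $V(P)-t\,\#P$, and call the maximum $\Psi(t)$. It exists by compactness, since only sets with $\#P\le e/t$ compete with the empty set. We have $\Psi(t)\in[\Lambda-e,\Lambda]$ and $\Psi(t/2)\ge\Psi(t)+\frac t2\#P_t$. Summing gives the first claim. Adding $u,w$ and then $v$ to $P_t$ increases $V$ by at least $\partial_1(\gamma(u),\gamma(v),\gamma(w))$, and increases the fee by at most $3t$. This gives the second claim.
\end{proof}

Suppose that $x=\gamma(v)$ is more than $r$ away from the endpoints of $\gamma$. Let $I(v,r)=[u,w]$, where $u$ is the last time before $v$, and $w$ the first time after $v$, at which $\gamma$ is at distance $r$ from $x$. Then $\gamma([u,w])\subset B(x,r)$. If $[u,w]$ misses $P_t$, the lemma gives
\begin{equation}\label{e:cross}
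D(\gamma([u,w]))\le3t,\qquad|\gamma(u)\gamma(w)|\ge2r-3t.
\end{equation}

\subsection{Balls with Extra Length}
Distance functions are $1$-Lipschitz and map connected sets onto intervals. Hence $\cH^1_\rho(E)\ge\diam E$ for connected $E$, and $\cH^1_\rho(B(y,s))\ge s$ whenever $B(y,s)\ne\Sigma$. In particular, \eqref{e:tele} applies to $\Phi(\rho)=\cH^1_\rho(\Sigma)$.

\begin{lemma}\label{l:merge}
Let $E_1,\dots,E_k\subset\Sigma$ be at mutual distances greater than $\rho$, and suppose that $\diam E_i+2\rho\le\rho'$ for all $i$. Then
\[
\sum_i\big(\cH^1_\rho(E_i)-\diam E_i-2\rho\big)\le\cH^1_\rho(\Sigma)-\cH^1_{\rho'}(\Sigma).
\]
\end{lemma}
\begin{proof}
Take a cover of $\Sigma$ by sets of diameter at most $\rho$. No member meets two of the $E_i$. The members that meet $E_i$ have total diameter at least $\cH^1_\rho(E_i)$. Replace them by their union, which has diameter at most $\diam E_i+2\rho$.
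\end{proof}

The first application is our substitute for doubling. Let $M\ge1$. Call $x\in X_n$ \emph{$M$-heavy} if $\#(X_n\cap B(x,M2^{-n}))>100M$, and \emph{$M$-light} otherwise.

\begin{lemma}\label{l:heavy}
We have $\sum_n2^{-n}\#\{x\in X_n:x\text{ is $M$-heavy}\}\lesssim_Me$. The $M$-light points of $X_n$ split into at most $100M$ classes, each of them $M2^{-n}$-separated.
\end{lemma}
\begin{proof}
The second statement follows by greedy coloring. For the first, let $W$ be a $2M2^{-n}$-net of the heavy points of $X_n$. Assign each point of $X_n$ within $2M2^{-n}$ of $W$ to a nearest point of $W$. Every heavy point is assigned, and each $w\in W$ receives $k_w>100M$ points. Put $\rho=2^{-n}/4$, and let $E_w$ be the union of the balls $B(x,\rho)$ over the points $x$ assigned to $w$. All these balls are at least $2\rho$ apart, so
\[
\cH^1_\rho(E_w)\ge\tfrac14k_w2^{-n},\qquad\diam E_w+2\rho\le5M2^{-n}\le\tfrac1{20}k_w2^{-n}.
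\]
By Lemma \ref{l:merge}, $\frac152^{-n}\sum_wk_w\le\cH^1_\rho(\Sigma)-\cH^1_{5M2^{-n}}(\Sigma)$. Now use \eqref{e:tele}.
\end{proof}

For the second application, call $p\in\Sigma$ \emph{$s$-crowded} if $\cH^1_{s/64}(B(p,s))\ge(2+\frac1{16})s$. Let $\nu(s)$ be the largest size of a $3s$-separated set of $s$-crowded points. Lemma \ref{l:merge} gives $\frac s{32}\nu(s)\le\cH^1_{s/64}(\Sigma)-\cH^1_{3s}(\Sigma)$, and so
\begin{equation}\label{e:crowd}
\sum_{s\text{ dyadic}}s\,\nu(s)\le Ce.
\end{equation}

\subsection{Counting Non-Flat Balls}
Let $N(t)$ be the largest number of balls $B(x_i,r_i)$, with $x_i\in K$ and $r_i<R/8$, such that
\[
D(B(x_i,r_i))>t,\qquad|x_ix_j|>8(r_i+r_j)\quad(i\ne j).
\]
The radii may be very different from each other.

\begin{proposition}\label{p:count}
$\int_0^\infty N(t)\,dt\le Ce$.
\end{proposition}
\begin{proof}
Fix a dyadic $t$ and a family of balls as above, and put $\tau=t/128$. The balls $B(x_i,8r_i)$ are disjoint, so at most $\#P_\tau$ of them meet $\gamma(P_\tau)$. Let $B(x,r)$ be a ball of the family for which $B(x,8r)$ does not. Write $x=\gamma(v)$ and $I=I(v,8r)$.

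We have $D(\gamma(I))\le3\tau$ and $3\tau+6t/7<t$. By \eqref{e:stable}, there is $y\in B(x,r)$ with
\[
t/7<h:=\dist(y,\gamma(I))\le r.
\]
Choose $v'\in I$ so that $p=\gamma(v')$ satisfies $|yp|=h$, and let $s$ be the dyadic number in $[2h,4h)$. Then $|px|\le2r$ and $t/4<s<4r$, so $I'=I(v',s)$ is contained in $I$. The ball $B(p,s)$ contains the sets $\gamma(I')$ and $B(y,h/2)$, which are at least $h/2>s/64$ apart. By \eqref{e:cross} and $3\tau<h/4$,
\[
\cH^1_{s/64}(B(p,s))\ge2s-3\tau+h/2\ge2s+h/4\ge(2+\tfrac1{16})s.
\]
So $p$ is $s$-crowded. If two balls of the family give the same $s$, their points $p$ are more than $6(r_i+r_j)>3s$ apart. Therefore
\[
N(t)\le\#P_{t/128}+\sum_{s>t/4}\nu(s).
\]
Multiply by $t$ and sum over dyadic $t$, using Lemma \ref{l:straight} and \eqref{e:crowd}. Since $N$ is nonincreasing, this bounds the integral.
\end{proof}

\begin{cor}\label{c:weak}
For $M\ge1$ and $0<\eta\le2$,
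\[
\sum_{n:\ M2^{-n}<R/8}2^{-n}\,\#\{x\in X_n:D(B(x,M2^{-n}))>\eta M2^{-n}\}\lesssim_Me/\eta.
\]
\end{cor}
\begin{proof}
Apply Lemma \ref{l:heavy} with $16M$. The heavy points contribute $\lesssim_Me$. At scale $n$, at most $1600M\,N(\eta M2^{-n})$ light points are counted. Finally, $\sum_n\eta M2^{-n}N(\eta M2^{-n})\le2\int_0^\infty N$.
\end{proof}

The next corollary is needed in Section \ref{s:suf}. One small defect can make $D$ large at many scales, so $D$ itself is not summable. The smaller of its values on two nearby, well separated balls is summable.

\begin{cor}\label{c:twin}
Consider a finite family of triples $(p,p',r)$ with $p,p'\in K$ and $17r<|pp'|\le100r$. Suppose that for any two of them, either the radii differ by a factor of at least $128$, or the radii have a common value $r$ and the points $p$ are more than $300r$ apart. Then
\[
\sum\min\big\{D(K\cap B(p,r)),\,D(K\cap B(p',r))\big\}\le C\ell(K).
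\]
\end{cor}
\begin{proof}
Take $R$ larger than $8$ times every radius. By Proposition \ref{p:count}, it suffices to show that the minimum exceeds $t$ for at most $N(t)$ triples. Say that $B(x_i,r_i)$ and $B(x_j,r_j)$ \emph{clash} if
\[
|x_ix_j|\le8(r_i+r_j)+\min(r_i,r_j).
\]
Go through the triples with minimum greater than $t$ in order of decreasing radius, keeping a collection of balls with no clashes. The two balls of a new triple do not clash with each other, nor with earlier balls of the same radius $r$. Suppose that two larger balls of the collection each clash with a new ball. Then $|x_ix_j|\le8(r_i+r_j)+118r$, so these two balls clash with each other, which is impossible. We may therefore remove at most one ball and add two. The final collection has at least as many balls as there are triples, and at most $N(t)$.
\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Theorem \ref{t:weak}]
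Since $\bi^2\le2$, we may assume that $\lambda^2\le2$. Apply Corollary \ref{c:weak} with $M=A$ and $\eta=\lambda^2$, and let $R\to\infty$. This gives the first inequality. The second follows from it, because the integral condition gives $\phi(0)=0$ and $\sum_{j\ge0}4^j\phi(2^{1-j})<\infty$. The last statement is proved in Appendix \ref{a:comb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nec}]
Let $\cP(\rho)$ consist of the finite sets $P\subset Z$ with the following property: for every $a\in Z$ there is $b\in P$ such that the arc of $\gamma$ between $a$ and $b$ has diameter at most $\rho$. Put $\Phi(\rho)=\inf_{P\in\cP(\rho)}V(P)$. Then \eqref{e:tele} applies to $\Phi$.

As $R$ is arbitrary, it suffices to sum over those $n$ for which $r=A2^{-n}<R/24$. Put $\tau=2^{-n-2}$. Call $x\in X_n$ \emph{good} if
\[
x\text{ is $6A$-light},\qquad B(x,3r)\cap\gamma(P_\tau)=\emptyset,\qquad D(B(x,3r))\le\tau.
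\]
At most $600A\,\#P_\tau$ light points fail the second condition. Since $\bh^2\le2$, Lemmas \ref{l:straight} and \ref{l:heavy} and Corollary \ref{c:weak} show that the balls whose centers are not good contribute $\lesssim_Ae$ in total.

Let $P\in\cP(\tau)$. Let $x=\gamma(v)$ be good, and put $I_x=I(v,3r)=[u,w]$. We claim that
\begin{equation}\label{e:dense}
\gamma(P\cap I_x)\text{ is $2\tau$-dense for }K\cap B(x,r).
\end{equation}
Take $y\in K\cap B(x,r)$ and set $\alpha=|\gamma(u)y|\in[2r,4r]$. By \eqref{e:cross}, $|\gamma(u)\gamma(w)|>4r$. So there is $v'\in I_x$ such that $p=\gamma(v')$ satisfies $|\gamma(u)p|=\alpha$. Lemma \ref{l:straight}, applied to $u,v,v'$ in increasing order, gives $|px|\le|3r-\alpha|+3\tau\le r+3\tau$. Hence $|py|\le2r+3\tau<2\alpha-\tau$. On the other hand,
\[
\min\{|py|,\,2\alpha-|py|\}=\partial(\gamma(u),p,y)\le\tau.
\]
So $|py|\le\tau$. By \eqref{e:glue}, there is $a\in Z$ with $|v'-a|+|\gamma(a)y|\le\tau$. Let $b\in P$ correspond to $a$ as in the definition of $\cP(\tau)$. The arcs from $v'$ to $a$ and from $a$ to $b$ stay within $2\tau$ of $y$. They therefore reach neither $u$ nor $w$, so $b\in I_x$. This proves \eqref{e:dense}.

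The finite set $\gamma(P\cap I_x)\subset\overline K$ can be moved into $K$ by an arbitrarily small perturbation, and $2\tau<2^{-n}$. Hence
\[
\bh(B(x,r))^2\,r\le D(\gamma(P\cap I_x)).
\]
By the triangle inequality, deleting all points of $P\cap I_x$ except the first and the last lowers $V(P)$ by at least the right hand side. Do this for all good $x$ in one of the classes of Lemma \ref{l:heavy}. Their intervals $I_x$ are disjoint, so the savings add up, and the resulting set belongs to $\cP(7r)$. Summing over the classes and taking the infimum over $P$, we get
\[
\sum_{x\in X_n\text{ good}}\bh(B(x,r))^2\,r\le600A\big(\Phi(\tau)-\Phi(7r)\big).
\]
Now sum over $n$ using \eqref{e:tele}.
\end{proof}

\section{Proof of Theorem \ref{t:suf}}\label{s:suf}
{\bf In this section, balls are balls of $K$.} Let $J\ge5$ be an integer, to be chosen at the end, and put $A_0=2^{J+18}$. The constants $C$ do not depend on $J$ or on $A\ge A_0$. Let $S_m$ be the sum of $\bh(Q)^2r(Q)$ over the balls $Q\in\G$ of radius $A2^{-m}$. We may assume that $\sum_mS_m<\infty$ and $\diam K>0$.

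\subsection{Flat Sets}

\begin{lemma}\label{l:chains}
Let $a\in Y\subset B(a,r)$. Suppose that $Y$ is $s$-separated and $D(Y)\le\delta$, where $0<2\delta\le s$.
\begin{enumerate}
\item[(i)] $Y$ is covered by two polygonal paths with vertices in $Y$, each starting at $a$ and of length at most $2r$. In particular, $\#Y\le1+4r/s$.
\item[(ii)] There are no three points of $Y\setminus\{a\}$ of which every pair $u,v$ satisfies $|uv|\ge\max(|au|,|av|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the bound on $\#Y$, it suffices to treat finite $Y$. On $Y\setminus\{a\}$ put $f(u)=|au|>2\delta$. Call distinct points $u,v$ \emph{opposite} if $|uv|\ge f(u)+f(v)-\delta$. Three pairwise opposite points would satisfy $\partial_1(u,v,w)\ge2f(v)-2\delta>\delta$ in every order, which is impossible. This proves (ii), since the pairs described there are opposite.

For distinct $u,v$ write $u\prec v$ if $|uv|\le f(v)-f(u)+\delta$. In that case $f(v)-f(u)>\delta$, and so $|uv|\le2(f(v)-f(u))$. Since $\partial(a,u,v)\le\delta$, any two points are opposite or comparable. If $u\prec v\prec w$, then
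\[
|uw|\le f(w)-f(u)+2\delta<f(u)+f(w)-\delta,
\]
so $u$ and $w$ are not opposite, and hence $u\prec w$. Thus $\prec$ is a partial order with no three pairwise incomparable elements. By Dilworth's theorem \cite{Di}, it is a union of two chains. These give the two paths.
\end{proof}

\subsection{Refining by $J$ Scales}
Call a finite set $Y\subset K$ an \emph{$n$-sample} if it is $2^{-n}$-separated and $2^{1-n}$-dense for $K$. Put $h_n(y)=D(B(y,6\cdot2^{-n}))$.

\begin{proposition}\label{p:step}
Let $Y$ be an $n$-sample and $T$ a minimal spanning tree of $Y$. Let $g$ be the number of edges of $T$ longer than $5\cdot2^{-n}$. Then there are an $(n+J)$-sample $Y'$, a set $Y^{\rm low}\subset Y$, and points $y^*\in Y$ for $y\in Y^{\rm low}$, such that
\begin{align*}
\mst(Y')\le{}&\mst(Y)+C2^{-n}(1+g)+C2^JS_{n+J+5}\\
&+2\sum_{y\in Y^{\rm low}}\min\{h_n(y),h_n(y^*)\}.
\end{align*}
Moreover, $127\le2^n|yy^*|\le640$, and $Y^{\rm low}$ is a union of at most $16001$ sets, each of them $4000\cdot2^{-n}$-separated.
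\end{proposition}

\begin{proof}
Rescale so that $n=0$, and write $h=h_0$. Put
\[
m=J+5,\qquad\sigma=2^{-m},\qquad\delta=7\sigma<2^{-7},\qquad\Theta=1+g+S_m/\sigma.
\]
Errors of size $C\Theta$ are acceptable. For $x\in X_m$ let $\Delta(x)=\bh(Q)^2r(Q)$, where $Q=B(x,A\sigma)$. Note that $A\sigma>8000$. We will also use the following consequence of the minimality of $T$:
\begin{equation}\label{e:mst}
|uv|\ge\max(|yu|,|yv|)\qquad\text{if $yu$ and $yv$ are distinct edges of $T$.}
\end{equation}

\noindent{\bf Step 1: Most of $T$ consists of long paths.}
Call $y\in Y$ \emph{flat} if $D(B(y,4000))\le\delta$. Let $E$ be the set of points of $X_m$ within distance $3$ of a non-flat vertex. By \eqref{e:stable}, $\Delta(x)\ge\delta-6\sigma=\sigma$ for $x\in E$. Each non-flat vertex is within $\sigma$ of a different point of $E$. So
\[
\#\{\text{non-flat vertices}\}\le\#E\le S_m/\sigma.
\]

Call an edge \emph{short} if its length is at most $5$. Call a vertex \emph{regular} if it is flat and has exactly two edges, both short. If a vertex has three or more short edges, then it is non-flat, and so are its neighbors along short edges. This follows from \eqref{e:mst} and Lemma \ref{l:chains}(ii). The edges between non-flat vertices form a forest, so
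\[
\sum_{y\in Y}(\deg y-2)_+\le2g+2\#E.
\]
The number of vertices of degree at most $1$ exceeds this sum by at most $2$. An irregular vertex is non-flat, or has an edge that is not short, or has degree at most $1$. Hence there are at most $C\Theta$ irregular vertices.

Removing the irregular vertices leaves at most $C\Theta$ paths, which we call \emph{runs}. Number the vertices of each run consecutively. Call a vertex \emph{deep} if it is more than $2\cdot10^4$ edges away from every irregular vertex. All but $C\Theta$ vertices are deep.

\smallskip
\noindent{\bf Step 2: Charts.}
Let $y_i$ be deep. By Lemma \ref{l:chains}(i), $B(y_i,3000)$ contains at most $12001$ vertices. So the run leaves this ball, and it has a vertex $a$ with $3000<|ay_i|\le3005$. Put $f(u)=|au|$. For $u,v\in B(y_i,1000)$, the side $uv$ is the shortest side of the triangle $a,u,v$. Flatness therefore gives
\begin{equation}\label{e:chart}
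|f(u)-f(v)|\le|uv|\le|f(u)-f(v)|+\delta.
\end{equation}

Along the vertices $y_j$ with $|j-i|\le200$, each step changes $f$ by at least $1-\delta$ and at most $5$. Also, $f$ is monotone along these vertices. Indeed, a change of direction at $y_j$ would give
\[
|y_{j-1}y_{j+1}|\le\max(|y_{j-1}y_j|,|y_jy_{j+1}|)-(1-\delta)+\delta,
\]
contrary to \eqref{e:mst}. Replacing $f$ by $-f$ if necessary, we assume that $f(y_j)$ increases with $j$. We call $f$ the \emph{chart} at $y_i$. For points of $B(y_i,1000)$,
\begin{equation}\label{e:order}
\partial_1(u,v,w)=\partial(u,v,w)\qquad\text{if }f(u)+\delta\le f(v)\le f(w)-\delta,
\end{equation}
since $uw$ is then a longest side by \eqref{e:chart}.

\smallskip
\noindent{\bf Step 3: Where to switch.}
Call a deep vertex $y_i$ \emph{low} if $h(y_i)\le h(y_i^*)$ for some choice of $y_i^*\in\{y_{i-128},y_{i+128}\}$. Let $Y^{\rm low}$ be the set of low vertices. Step 2 gives $127\le|yy^*|\le640$. By Lemma \ref{l:chains}(i), at most $16001$ vertices lie within $4000$ of a flat vertex. So greedy coloring splits $Y^{\rm low}$ as required.

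If $y_i$ and $y_{i+128}$ are both deep, then one of them is low. Call the part of a run between two consecutive low vertices a \emph{piece}. Then a piece has at most $129$ edges. Call a vertex \emph{inner} if it has two edges and both belong to pieces. Inner vertices are deep, and all but $C\Theta$ vertices are inner.

\smallskip
\noindent{\bf Step 4: Replacing a piece.}
Consider a piece from $x=y_i$ to $z=y_j$, $i<j$, and let $f$ be the chart at $x$. Choose $x'\in X_m$ with $|xx'|\le\sigma$. Different pieces give different points $x'$. By \eqref{e:def}, there is a set $W_0\subset K$ which is $\sigma$-dense for $B(x,1000)$ and satisfies
\[
D(W_0)\le\Delta(x')+\sigma/\#Y.
\]
Let $W$ be a $2\delta$-net of $W_0\cap B(x,1000)$. Then $W$ is $15\sigma$-dense for $B(x,999)$, and the values of $f$ on $W$ are $\delta$-separated.

Let $w_1,\dots,w_k$ be the points of $W$ with $f(x)+\delta\le f(w)\le f(z)-\delta$, in order of increasing $f$. Then $k\le C/\sigma$. Replace the piece by the path $x,w_1,\dots,w_k,z$. We claim that this path has length at most
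\begin{equation}\label{e:piece}
|xz|+kD(W)+h(x)+h(z).
\end{equation}
We may assume that $k\ge1$. Choose $w_0,w_{k+1}\in W$ within $15\sigma$ of $y_{i-1}$ and $y_{j+1}$ respectively. By \eqref{e:order},
\[
\sum_{l=0}^k|w_lw_{l+1}|-|w_0w_{k+1}|=\sum_{l=1}^k\partial_1(w_0,w_l,w_{l+1})\le kD(W).
\]
Also $|w_0w_{k+1}|\le|w_0x|+|xz|+|zw_{k+1}|$. Hence the new path has length at most
\[
|xz|+kD(W)+\partial_1(w_0,x,w_1)+\partial_1(w_k,z,w_{k+1}).
\]
Since $W$ has a point within $15\sigma$ of $y_{i+1}$, we have $f(w_1)\le f(x)+5+15\sigma$. So $w_0,w_1\in B(x,6)$, and \eqref{e:order} gives $\partial_1(w_0,x,w_1)\le h(x)$. The same argument applies at $z$. This proves \eqref{e:piece}.

The old piece had length at least $|xz|$. So replacing all the pieces increases the length of $T$ by at most $C\Theta+2\sum_{Y^{\rm low}}h(y)$. Only inner vertices are removed.

\smallskip
\noindent{\bf Step 5: Reaching the rest of $K$.}
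At each flat vertex $y$ that is not inner, attach the two paths that Lemma \ref{l:chains} gives for a $2\delta$-net of $B(y,2)$ containing $y$. This costs at most $8$ for each $y$. Attach each point of $E$, as a leaf, to a non-flat vertex within distance $3$. All vertices added in Steps 4 and 5 are regarded as distinct, even if they sit at the same point of $K$. We obtain a finite tree $T'$, with at most $C\Theta$ leaves and of length at most
\[
\mst(Y)+C\Theta+2\sum_{y\in Y^{\rm low}}h(y).
\]

We check that the vertices of $T'$ are $32\sigma$-dense for $K$. Let $q\in K$ and let $y$ be a nearest point of $Y$, so that $|qy|\le2$. If $y$ is not inner, then $q$ is within $2\delta$ of a vertex of $T'$ by construction.

Suppose that $y=y_l$ is inner, and let $\tilde f$ be the chart at $y_l$. If $\tilde f(q)>\tilde f(y_{l+1})$, then \eqref{e:chart} gives $|qy_{l+1}|\le|qy_l|-(1-\delta)+\delta<|qy_l|$, which is impossible. Similarly $\tilde f(q)\ge\tilde f(y_{l-1})$. So one of the two edges $uv$ at $y_l$ satisfies $|uq|+|qv|\le|uv|+2\delta$. Use the notation of Step 4 for the piece containing this edge. By \eqref{e:chart},
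\[
f(x)-\tfrac32\delta\le f(q)\le f(z)+\tfrac32\delta.
\]
Choose $w\in W$ with $|qw|\le15\sigma$. If $w$ is one of $w_1,\dots,w_k$, we are done. If $f(w)<f(x)+\delta$, then $|f(q)-f(x)|\le22\sigma$, and so $|qx|\le29\sigma$. If $f(w)>f(z)-\delta$, then likewise $|qz|\le29\sigma$.

\smallskip
\noindent{\bf Step 6: Thinning.}
Let $Y'$ be a $2^{-J}$-net of the set of points occupied by vertices of $T'$. Since $32\sigma=2^{-J}$, it is a $J$-sample. Mark one vertex at each point of $Y'$. As long as there is an unmarked vertex of degree $1$ or $2$, remove it, and in the second case join its two neighbors. This increases neither the length nor the number of leaves.

The remaining unmarked vertices have degree at least $3$, so the sum of their degrees is at most three times the number of leaves. Move each of them to a point of $Y'$ within distance $2^{-J}$. This costs at most $C\Theta$ and gives a connected graph on $Y'$. Since $h(y)=\min\{h(y),h(y^*)\}$ on $Y^{\rm low}$, the proposition follows.
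\end{proof}

\subsection{Averaging over the Starting Scale}
Choose $n_0$ with $\diam K\le2^{-n_0}<2\diam K$. For $n_0-J<n\le n_0$ let $Y_n$ be a single point, which is an $n$-sample. Define $Y_{n+J}$ from $Y_n$ by Proposition \ref{p:step}, and let $g_n$ be the corresponding value of $g$. This gives an $n$-sample for every $n>n_0-J$. In particular, $K$ is totally bounded.

Fix $n_1\ge n_0$, put $\eta=2^{-n_1-3}$, and let $F$ be an $\eta$-net of $K$. Then $F$ is finite. We bound the errors in Proposition \ref{p:step}, for $n_0-J<n\le n_1$, in terms of $\ell(F)$.

Removing the $g_n$ long edges splits $Y_n$ into $g_n+1$ sets, which by minimality are more than $5\cdot2^{-n}$ apart. Their closed $2^{1-n}$-neighborhoods cover $F$, they are more than $2^{-n}$ apart, and each of them meets $F$. So an optimal path through $F$ has at least $g_n$ steps longer than $2^{-n}$. Hence
\[
\sum_n2^{-n}g_n\le2\ell(F).
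\]

For $y\in Y_n^{\rm low}$ choose $p,p'\in F$ within $\eta$ of $y,y^*$, and put $r=7\cdot2^{-n}$. Since $\eta\le2^{-n}/8$, \eqref{e:stable} gives
\[
h_n(y)\le D(F\cap B(p,r))+6\eta,\qquad h_n(y^*)\le D(F\cap B(p',r))+6\eta.
\]
Split the triples $(p,p',r)$ according to $n$ modulo $7$ and according to the $16001$ classes of Proposition \ref{p:step}. Corollary \ref{c:twin}, for the space $F$, applies to each part. Moving the points of $Y_n$ into $F$ also shows that $\#Y_n\le1+2^{n+1}\ell(F)$. Therefore
\begin{align*}
\sum_n\sum_{y\in Y_n^{\rm low}}\min\{h_n(y),h_n(y^*)\}&\le C\ell(F)+6\eta\sum_n\big(1+2^{n+1}\ell(F)\big)\\
&\le C\ell(F)+\sum_n2^{-n}.
\end{align*}

Now add the inequalities of Proposition \ref{p:step} for $n_0-J<n\le n_1$. They telescope to
\[
\sum_{n=n_1+1}^{n_1+J}\mst(Y_n)\le C_1\ell(F)+C2^J\Big(\diam K+\sum_mS_m\Big),
\]
where $C_1$ is absolute. For $n\ge n_1+6$ the set $Y_n$ is $\eta/4$-dense for $K$. Moving the points of $F$ into $Y_n$ then shrinks their distances by a factor of at most $2$. So $\ell(F)\le2\ell(Y_n)\le4\mst(Y_n)$, and the left hand side above is at least $\frac{J-5}4\ell(F)$.

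We now fix $J\ge4C_1+9$. As $\ell(F)$ is finite, we conclude that
\[
\ell(F)\le C2^J\Big(\diam K+\sum_mS_m\Big).
\]
Every finite $F'\subset K$ satisfies $\ell(F')\le\ell(F)+2\eta\,\#F'$. Letting $n_1\to\infty$ proves Theorem \ref{t:suf}.\qed

\section{Proof of Theorem \ref{t:hilb}}\label{s:hilb}
Write $\omega(x,r)=r\,\beta_\Gamma(B(x,r))$, which does not decrease when the ball is enlarged. Put $e_\Gamma=\cH^1(\Gamma)-\diam\Gamma$.

\subsection{The Upper Bound}
Hilbert space satisfies the convexity hypothesis with $p=2$ and $c=1/8$, so we treat the general case. Implicit constants may depend on $A,p,c$. We may assume that $e_\Gamma<\infty$. By enlarging $A$ and the sets $X_n$, we may also assume that $A\ge8$ and that each $X_n$ is a net of $\Gamma$.

We use the standard relation between convexity and excess (compare \cite{BM1,DS}). If $\mathsf L$ is the line through $a\ne b$, then
\begin{equation}\label{e:convex}
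2c\,\dist(y,\mathsf L)^p\le\|y-a\|^{p-1}\partial_1(a,y,b).
\end{equation}
To see this for $y\ne a$, let $u,v$ be the unit vectors in the directions of $y-a$ and $b-a$, and let $\xi$ be a functional of norm one with $\xi(v)=1$. From $\|b-y\|\ge\xi(b-y)$ we get $\partial_1(a,y,b)\ge\|y-a\|(1-\xi(u))$. Also $1-\xi(u)\ge2-\|u+v\|\ge2c\|u-v\|^p$, and $\dist(y,\mathsf L)\le\|y-a\|\,\|u-v\|$.

Let $J\ge1$ be an integer to be chosen. For $x\in X_n$ put $r=A2^{-n}$ and $\sigma=2^{-n-J}$. Let $\Delta_n(x)$ be the infimum of $D(Y)$ over the sets $Y\subset\Gamma$ that are $\sigma$-dense for $\Gamma\cap B(x,2r)$. Apply Theorem \ref{t:nec} with the constant $2^{J+1}A$ and with $X_n$ in the role of $X_{n+J}$ (Remark \ref{r:partial}). Together with \eqref{e:cont}, it gives
\begin{equation}\label{e:Delta}
\sum_n\sum_{x\in X_n}\Delta_n(x)\lesssim_Je_\Gamma.
\end{equation}
Let $\omega'$ be the maximum of $\omega(x',A\sigma)$ over $x'\in X_{n+J}\cap B(x,2r)$. We claim that
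\begin{equation}\label{e:recur}
\omega(x,r)^p\lesssim r^{p-1}\Delta_n(x)+(\omega')^p,
\end{equation}
with a constant independent of $J$.

If $\diam\Gamma\le8\sigma$, then $\omega(x,r)\le\omega'$. So assume that $\diam\Gamma>8\sigma$. Let $Y$ be as in the definition of $\Delta_n(x)$. We may take $Y$ compact and contained in $B(x,3r)$. Let $\mathsf L$ be the line through two points that realize its diameter. By \eqref{e:convex}, $Y$ lies within a distance $\theta$ of $\mathsf L$, where $\theta^p\lesssim r^{p-1}D(Y)$. It suffices to show that $\dist(z,\mathsf L)\le3\theta+4\omega'$ for $z\in\Gamma\cap B(x,r)$. This is clear if $\omega'\ge\sigma/4$.

Otherwise, take any $\omega''\in(\omega',\sigma/4)$. By connectedness there is $z'\in\Gamma$ with $\|z-z'\|=4\sigma$. Choose $y,y'\in Y$ within $\sigma$ of $z,z'$, and choose $x'\in X_{n+J}$ within $\sigma$ of $z$. The points $z,y,y'$ lie in $B(x',6\sigma)$, so they are within $\omega''$ of three collinear points $\bar z,\bar y,\bar y'$. We have $\|\bar z-\bar y\|\le\frac32\sigma\le\|\bar y'-\bar y\|$. Hence $\bar z=(1-t)\bar y+t\bar y'$ with $|t|\le1$. So $z$ is within $4\omega''$ of $(1-t)y+ty'$, which is within $3\theta$ of $\mathsf L$. This proves \eqref{e:recur}.

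Put $T_n=2^{n(p-1)}\sum_{x\in X_n}\omega(x,A2^{-n})^p$. Each $4A$-heavy point contributes at most $A^p2^{-n}$ to $T_n$. For the $4A$-light points we use \eqref{e:recur}, in which a given $x'$ occurs for at most $400A$ of them. By Lemma \ref{l:heavy}, \eqref{e:cont} and \eqref{e:Delta},
\[
T_n\le a_n+C_22^{-J(p-1)}T_{n+J},\qquad\sum_na_n\lesssim_Je_\Gamma,
\]
where $a_n\ge0$ and $C_2$ does not depend on $J$. Choose $J$ so that $C_22^{-J(p-1)}\le\frac12$. Since $\#X_n\le1+2^n\ell(\Gamma)$, the numbers $T_n$ stay bounded as $n\to\infty$. Iterating gives $T_n\le\sum_{j\ge0}2^{-j}a_{n+jJ}$, and so $\sum_nT_n\lesssim e_\Gamma$.

\subsection{The Lower Bound}
Now $\Gamma$ lies in a Hilbert space, $p=2$ and $A\ge20$. With $\rho=2^{-n}$ we show that
\begin{equation}\label{e:lower}
\cH^1_{\rho/2}(\Gamma)\le\cH^1_\rho(\Gamma)+C(T_n+T_{n+2}).
\end{equation}
Since $\cH^1_\rho(\Gamma)\le\diam\Gamma$ for large $\rho$, summing over $n$ then gives $e_\Gamma\le C\sum T_n$, as required.

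Take a cover of $\Gamma$ by subsets of diameter at most $\rho$. Keep the members of diameter at most $\rho/2$. Assign every other member $U$ to a point $x\in X_n$ with $U\subset E_x:=\Gamma\cap B(x,2\rho)$.

\smallskip
\noindent{\bf Case 1:} $\omega(x,2\rho)<\rho/10$. Choose a line within distance $w<\rho/10$ of all points of $E_x$, with $w$ as close to $\omega(x,2\rho)$ as we wish. A slab perpendicular to this line, of width $b\in[\rho/6,\rho/3]$, meets $E_x$ in a set of diameter at most
\[
\sqrt{b^2+4w^2}\le\min\{\rho/2,\ b+12w^2/\rho\}.
\]
If at most $12$ sets $U$ are assigned to $x$, cut each of them by three slabs of width $\frac13\diam U$. This costs at most $Cw^2/\rho$. If more are assigned, replace all of them by the parts of $E_x$ in $12$ slabs of width $\rho/3$. This costs nothing. So the total cost in this case is at most $CT_n$, up to an arbitrarily small error.

\smallskip
\noindent{\bf Case 2:} $\omega(x,2\rho)\ge\rho/10$. Discard the sets assigned to $x$, and cover $E_x$ by the balls $B(x',\rho/4)$ with $x'\in X_{n+2}\cap B(x,3\rho)$. For such a point $x'$ we have $B(x',A\rho/4)\supset B(x,2\rho)$. So $x'$ contributes at least $\rho/25$ to $T_{n+2}$. Each ball needs to be added only once, so the total cost in this case is at most $CT_{n+2}$.

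\smallskip
This proves \eqref{e:lower}, and with it Theorem \ref{t:hilb}.\qed

\section{Appendix}

\subsection{Proofs of the Parametrization Statements}\label{a:param}
These facts are essentially known. For the description of Lipschitz images by orderings of finite subsets, compare \cite{BK}.

\begin{proof}[Proof of Lemma \ref{l:param}]
For finite $F\subset K$, length along an optimal path gives a map $\psi:F\to[0,L]$ with $|xy|\le|\psi(x)-\psi(y)|$. By compactness of $[0,L]^K$, there is such a map on all of $K$. Let $Z$ be the closure of $\psi(K)$, and let $\gamma$ be the continuous extension of $\psi^{-1}$. Since $L=\ell(K)\le\diam Z$, the set $Z$ contains $0$ and $L$.

Choose $a\le b$ in $Z$ with $|\gamma(a)\gamma(b)|=\diam K$. Then
\[
\diam K\le a+|\gamma(0)\gamma(L)|+(L-b)\le|\gamma(0)\gamma(L)|+L-\diam K,
\]
which is the bound on $e$.
\end{proof}

\begin{proof}[Proof of \eqref{e:cont}]
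Assume that $\cH^1(\Gamma)<\infty$. Then any two points of $\Gamma$ are joined by an injective arc in $\Gamma$, and the length of such an arc is the $\cH^1$ measure of its image (see \cite{AO}). Start with an arc joining two points that realize $\diam\Gamma$. Given a finite set $F\subset\Gamma$, join its points one at a time to the set already built, stopping each new arc when it first meets that set. The result is a finite tree of length at most $\cH^1(\Gamma)$. It can be traversed using the first arc once and everything else twice. Hence $\ell(F)\le2\cH^1(\Gamma)-\diam\Gamma$.
\end{proof}

\subsection{Sharpness of Theorem \ref{t:weak}}\label{a:comb}
As in \cite[Example 3.3.1]{S-survey}, we work in $\R^2$ with the $\ell_1$ norm. Let $M=2^k$ with $k\ge2$. Let $\Gamma$ be the union of $[0,1]\times\{0\}$ and the teeth
\[
\{jM^{-i}\}\times[0,M^{-i-1}],\qquad1\le i\le M,\quad0<j<M^i.
\]
Then $\cH^1(\Gamma)\le2$. Take any multiresolution family for $\Gamma$ with $A\ge2$.

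Fix $i$, put $h=M^{-i-1}$, and let $2^{-n}=2^lh$ with $0\le l\le k-2$. Different pairs $(i,l)$ give different $n$. The three points $(jM^{-i}\pm2^{-n},0)$ and $(jM^{-i},h)$ have $\partial=2h$. They lie in a ball $Q\in\G$ of radius $A2^{-n}$ centered within $2^{-n}$ of the foot of the tooth, and different $j$ give different balls. For these balls $\bi(Q)^2\ge2^{1-l}/A$. Summing over $j$, $i$ and $l$, we get
\[
\sum_{Q\in\G}\phi(\bi(Q))\,r(Q)\ge\frac A2\sum_{l=0}^{k-2}2^l\,\phi\Big(\sqrt{2^{1-l}/A}\Big).
\]
If $\int_0^2\phi(t)t^{-3}dt=\infty$, this tends to infinity with $k$.

The triangles used here have all sides comparable to $2^{-n}$. So the infimum over samples in \eqref{e:def} cannot be replaced by a supremum over well separated triples.

\subsection{Table of Notation}
\begin{tabular}{l@{\hspace{.6in}}l}
{\bf Symbol}&{\bf Location}\\
$\G,\ X_n,\ \ell,\ \mst,\ \partial_1,\ \partial,\ D,\ \beta_K,\ \bi$&subsection 1.1\\
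$\bh$&\eqref{e:def}\\
$Z,\ \gamma,\ e,\ \Sigma,\ R,\ \Lambda$&subsection 2.1\\
$V,\ P_t,\ I(v,r)$&subsection 2.2\\
heavy, light, crowded&subsection 2.3\\
$N(t)$&subsection 2.4\\
$h_n$, flat, regular, deep, low, inner&subsection 3.2\\
$\omega,\ e_\Gamma,\ T_n$&Section \ref{s:hilb}
\end{tabular}

\begin{thebibliography}{Sch07c}

\bibitem[AO17]{AO} G. Alberti and M. Ottolini. On the structure of continua with finite length and Golab's semicontinuity theorem. {\em Nonlinear Anal.}, 153:35--55, 2017.

\bibitem[BM20]{BM1} M. Badger and S. McCurdy. Subsets of rectifiable curves in Banach spaces I: sharp exponents in traveling salesman theorems. arXiv:2002.11878.

\bibitem[BM22]{BM2} M. Badger and S. McCurdy. Subsets of rectifiable curves in Banach spaces II: universal estimates for almost flat arcs. arXiv:2208.10288.

\bibitem[BK24]{BK} R. Balka and T. Keleti. Lipschitz images and dimensions. {\em Adv. Math.}, 446, 2024.

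\bibitem[Bis22]{B} C. J. Bishop. The traveling salesman theorem for Jordan curves. {\em Adv. Math.}, 404, 2022.

\bibitem[DS21]{DS} G. C. David and R. Schul. A sharp necessary condition for rectifiable curves in metric spaces. {\em Rev. Mat. Iberoam.}, 37, 2021. arXiv:1902.04030.

\bibitem[Dil50]{Di} R. P. Dilworth. A decomposition theorem for partially ordered sets. {\em Ann. of Math. (2)}, 51:161--166, 1950.

\bibitem[Hah05]{H} I. Hahlomaa. Menger curvature and Lipschitz parametrizations in metric spaces. {\em Fund. Math.}, 185(2):143--169, 2005.

\bibitem[Hah07]{H2} I. Hahlomaa. Curvature integral and Lipschitz parametrization in 1-regular metric spaces. {\em Ann. Acad. Sci. Fenn. Math.}, 32, 2007.

\bibitem[Jon90]{J} P. W. Jones. Rectifiable sets and the traveling salesman problem. {\em Invent. Math.}, 102(1):1--15, 1990.

\bibitem[Kra21]{K} J. Krandel. The traveling salesman theorem for Jordan curves in Hilbert space. arXiv:2107.07017.

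\bibitem[Li22]{Li} S. Li. Stratified $\beta$-numbers and traveling salesman in Carnot groups. {\em J. London Math. Soc. (2)}, 106, 2022.

\bibitem[{\L}oc08]{Lo} R. \L ochowski. On truncated variation of Brownian motion with drift. {\em Bull. Pol. Acad. Sci. Math.}, 56, 2008.

\bibitem[Oki92]{O} K. Okikiolu. Characterization of subsets of rectifiable curves in $\R^n$. {\em J. London Math. Soc. (2)}, 46(2):336--348, 1992.

\bibitem[Sch07a]{S-AR} R. Schul. Ahlfors-regular curves in metric spaces. {\em Ann. Acad. Sci. Fenn. Math.}, 32, 2007. arXiv:math/0605454.

\bibitem[Sch07b]{S-survey} R. Schul. Analyst's traveling salesman theorems. A survey. {\em Contemp. Math.}, 432, 2007.

\bibitem[Sch07c]{S} R. Schul. Subsets of rectifiable curves in Hilbert space---the analyst's TSP. {\em J. Anal. Math.}, 103:331--375, 2007. arXiv:math/0602675.

\end{thebibliography}

\end{document}
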